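\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem*{notation}{Notation}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fc}{\mathcal{F}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}

\title[Square-root cancellation and extractors for varieties]{Square-root cancellation on arbitrary varieties and extractors with exponentially small error}
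\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a map on $\F_q^n$, computable in deterministic polynomial time, whose values are equidistributed on every absolutely irreducible variety of dimension $k$ and degree $d$, as soon as $q$ exceeds a polynomial in $n$ and $d$. With $M$ possible outputs, the statistical distance to uniform is at most $(M/q^{(1-\eta)k})^{1/2}$, for any fixed $\eta>0$ and in any characteristic. This gives extractors for varieties with almost all of the entropy and essentially optimal error. The extractor of Guo, Volk, Jalan and Zuckerman has error $q^{-\Omega(1)}$, and error $q^{-\Omega(k)}$ was known in all dimensions for affine subspaces. The main step is to show that a product of multiplicative characters of large, pairwise coprime orders has square-root cancellation on every variety of bounded degree, however singular. Generic vanishing applies to one Galois conjugate of the sum, and Deligne's theorem then bounds all of them.
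\end{abstract}

\maketitle

\section{Introduction}

In this paper, $\F_q$ is a finite field of characteristic $p$ with algebraic closure $\Fb$, and $n\ge k\ge 1$, $d\ge1$ are integers. A \emph{variety} is a reduced closed subscheme of an affine space, possibly reducible. Its \emph{degree} is the sum of the degrees of its irreducible components over $\Fb$.

\subsection{The case of affine subspaces}

For a map $E$ with values in a finite set $\Omega$, and a nonempty finite subset $S$ of its domain, let
\[\Delta(E,S)=\frac12\sum_{\omega\in\Omega}\left|\frac{|\{x\in S: E(x)=\omega\}|}{|S|}-\frac1{|\Omega|}\right|.\]
One calls $E$ an \emph{extractor} with error $\varepsilon$ for a class of sets if $\Delta(E,S)\le\varepsilon$ for every $S$ in the class. For the $k$-dimensional affine subspaces of $\F_q^n$, with $q$ large, a random map has error about $(|\Omega|/q^k)^{1/2}$. The problem is to match this with a map computable in time polynomial in the input length
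\[L=\lceil n\log_2q\rceil.\]

Gabizon and Raz \cite{GR08} extract $k-1$ field elements when $q\ge n^{C}$, with an error $q^{-\Omega(1)}$ that does not improve with $k$. Bourgain, Dvir and Leeman \cite{BDL16} reached error $q^{-\Omega(k)}$, with almost $k/2$ output elements, for most primes $q\ge n^{C\log\log n}$. This was extended to all primes of that size in \cite{GVJZ23}. Recently, Chattopadhyay \cite{Cha26} obtained $(1-\delta)k$ elements and error $q^{-\Omega(k)}$ over all fields of size $q\ge n^{C(\delta)}$. The last three results rest on estimates for nondegenerate exponential sums, due to Deligne, Adolphson--Sperber and Denef--Loeser.

\subsection{Arbitrary varieties}

Extractors for the sets $V(\F_q)$, with $V$ a variety, were introduced by Dvir \cite{Dvi12}. He gave one construction over exponentially large fields, and one for varieties with more than $q^{n/2}$ points. The best general result that we know of is due to Guo, Volk, Jalan and Zuckerman \cite[Theorem 1]{GVJZ23}. They extract almost all the entropy from absolutely irreducible varieties of degree $d$, with error $\varepsilon$, provided that
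\begin{equation}\label{eq:GVJZ}
q\ge (nd/\varepsilon)^{C}.
\end{equation}
Their argument cuts $V$ into curves, so the error is again $q^{-\Omega(1)}$ whatever the dimension. They name the reduction of the field size \eqref{eq:GVJZ} as the main remaining challenge \cite[\S1.5]{GVJZ23}. We show that the error of a random map can essentially be attained on all varieties.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and maps $\rho:\F_q^n\to\Q\cap[0,1)$, computable in deterministic time polynomial in $L$, with the following property. For $M\ge1$, let
\[E_M:\F_q^n\to\{0,\dots,M-1\},\qquad E_M(x)=\lfloor M\rho(x)\rfloor.\]
Then, for every variety $V\subset\A^n$ over $\F_q$ of dimension at most $k$ and degree at most $d$, with $V(\F_q)\ne\emptyset$,
\[\Delta(E_M,V(\F_q))\le (2dL)^{Ck}\,\frac{\sqrt{Mq^k}}{|V(\F_q)|}.\]
\end{theorem}

The map $\rho$ is a sum of power residue symbols, given in \eqref{eq:rho}. It depends neither on $k$ nor on $d$.

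\begin{corollary}\label{cor:main}
For every $\eta>0$ there is a constant $C_\eta$ such that the following holds when $q\ge(2nd)^{C_\eta}$. If $V$ is as in Theorem \ref{thm:main} and has an absolutely irreducible component of dimension $k$ defined over $\F_q$, then for all $M\ge1$,
\[\Delta(E_M,V(\F_q))\le\left(\frac{M}{q^{(1-\eta)k}}\right)^{1/2}.\]
\end{corollary}

\begin{remarks}\label{rem:main}\leavevmode
\begin{enumerate}
\item Over fields of polynomial size, one can thus extract $(1-3\eta)k\log_2q$ bits with error $q^{-\eta k}$, or one bit with error $O(q^{-(1-\eta)k/2})$. In \eqref{eq:GVJZ}, this replaces $1/\varepsilon$ by $(1/\varepsilon)^{1/k}$. The case $d=1$ recovers the parameters of \cite{Cha26} quoted above. Fields of constant size, also asked about in \cite{GVJZ23}, remain out of reach.
\item The exponent $k/2$ cannot be improved. If $k<n$ and $t:\F_q^n\to\mathbb{C}$ has modulus $1$, then the average of $|\sum_{x\in A}t(x)|^2$ over the $k$-dimensional affine subspaces $A$ is
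\[q^k+q^k(q^k-1)\frac{|\sum_xt(x)|^2-q^n}{q^n(q^n-1)}\ge \frac{q^k}{2}.\]
So every map to $\{0,1\}$ has error at least $q^{-k/2}/3$ on some $A$.
\end{enumerate}
\end{remarks}

\begin{notation}
We write $e(z)=\exp(2\pi iz)$, and $\varphi$ for Euler's function. Constants implied by $O(\cdot)$ and $\ll$ are absolute, except for the parameters shown as subscripts.
\end{notation}

\subsubsection{Equations of low degree and polynomial images}

The same maps $E_M$ work for two wider classes of sources.

\begin{definition}
A variety $X\subset\A^N$ over a field has \emph{type $(k,d)$} if it is the zero set, inside a variety of dimension at most $k$ and degree at most $d$, of any number of polynomials of degree at most $d$, all defined over that field.
\end{definition}

For a polynomial map $F=(F_1,\dots,F_n):\A^N\to\A^n$, we let
\[c(X,F)=\dim\{(x,x')\in X\times X: F(x)=F(x')\}.\]

\begin{theorem}\label{thm:images}
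Let $X\subset\A^N$ have type $(k,d)$ over $\F_q$, with $X(\F_q)\neq\emptyset$, and let $F:\A^N\to\A^n$ be given by polynomials over $\F_q$ of degree at most $d$. With $C$ and $E_M$ as in Theorem \ref{thm:main},
\[\Delta(E_M\circ F,X(\F_q))\le(2dL)^{Ck}\,\frac{\sqrt{Mq^{c(X,F)}}}{|X(\F_q)|}.\]
\end{theorem}

The ratio $q^{c(X,F)}/|X(\F_q)|^2$ is the geometric counterpart of the collision probability of the source. The bound thus has the shape of the leftover hash lemma \cite{ILL89}, with no random seed.

\begin{example}\label{ex:sources}
A variety $X\subset\A^n$ of dimension $s\ge 1$ defined by equations of degree at most $d$ has type $(n,d)$. If $|X(\F_q)|\ge q^s/2$, the error is at most $(M/q^{(1-\eta)s})^{1/2}$ once $q\ge(2nd)^{C_\eta n/s}$. Here $\deg X$ can be as large as $d^{n-s}$, and \eqref{eq:GVJZ} requires $q$ to exceed a power of $\deg X$.

Likewise, if $F:\A^k\to\A^n$ has degree at most $d$ and finite fibres, the conclusion of Corollary \ref{cor:main} holds for $E_M\circ F$ on $\F_q^k$ once $q\ge(2nd)^{C_\eta}$. The extractors for polynomial sources in \cite{DGW09,GVJZ23} need $q\ge d^{\Omega(k)}$.
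\end{example}

\begin{remark}
Those two papers assume only that $F$ has full rank, which is not enough for exponentially small error. The birational map $(z,y_2,\dots,y_k)\mapsto(z,zy_2,\dots,zy_k)$ sends a proportion $1/q$ of the points to the origin, so any extractor with $M\ge2q$ outputs has error at least $1/(2q)$.
\end{remark}

\subsection{Character sums without smoothness hypotheses}

Square-root cancellation in a given sum in several variables is usually proved under smoothness and transversality assumptions, as in \cite{Kat08}, and the bounds weaken in the presence of singularities \cite{Roj05}. Generic vanishing and stratification theorems need no such assumptions, but apply to most members of a family of sums. See \cite{KL85,FK01} for additive twists, \cite{GL96,FFK21,BS26} for multiplicative twists, and \cite{Xu20} for translates. The exceptional members depend on the variety, whereas an extractor needs one sum that is good for all varieties. The next theorem provides such sums. We put
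\begin{equation}\label{eq:B}
B(k,d,R)=(9kd^2R)^{11k}.
\end{equation}

\begin{theorem}\label{thm:sums}
Let $Q_1,\dots,Q_n\in\F_q[T]$ be squarefree and nonconstant, and let $R=\sum_i\deg Q_i$. Let $\chi_i$ be a Dirichlet character modulo $Q_i$, of order $m_i$. Assume that
\[m_1,\dots,m_n\text{ are pairwise coprime}\qquad\text{and}\qquad\varphi(m_i)>B(k,d,R)\quad(1\le i\le n).\]
Let $X$ and $F$ be as in Theorem \ref{thm:images}. Then, for every additive character $\psi$ of $\F_q$ and every polynomial $f$ over $\F_q$ of degree at most $d$,
\[\Bigg|\sum_{x\in X(\F_q)}\psi(f(x))\prod_{i=1}^n\chi_i(F_i(x)-T)\Bigg|\le B(k,d,R)\,q^{c(X,F)/2}.\]
\end{theorem}

\begin{example}
Take $Q_i=T$. If $\chi_1,\dots,\chi_n$ are characters of $\F_q^\times$ of pairwise coprime orders $m_i$ with $\varphi(m_i)>B(k,d,n)$, then
\[\Big|\sum_{x\in V(\F_q)}\chi_1(x_1)\cdots\chi_n(x_n)\Big|\le B(k,d,n)\,q^{k/2}\]
for every variety $V\subset\A^n$ over $\F_q$ of dimension $k$ and degree at most $d$.
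\end{example}

Such characters of $\F_q^\times$ need not exist. With general moduli, however, $m_i$ can be exponentially large in a power of $\deg Q_i$, while $B(k,d,R)$ is polynomial in $R$. The hypotheses can then be met over every finite field.

\begin{corollary}\label{cor:universal}
There is an absolute constant $C'$ such that, for all $n,k,d,q$, some function $t:\F_q^n\to\mathbb{C}$ of modulus $1$ satisfies
\[\Big|\sum_{x\in V(\F_q)}t(x)\psi(f(x))\Big|\le(2nd)^{C'k}q^{k/2}\]
for all $V$ as in Theorem \ref{thm:main} and all $\psi,f$ as in Theorem \ref{thm:sums}.
\end{corollary}

To prove Theorem \ref{thm:sums}, we do not show that the cohomology of the given sum vanishes. Since the $m_i$ are coprime, its Galois conjugates are the sums attached to all tuples $(\chi_1^{a_1},\dots,\chi_n^{a_n})$ with $a_i\in(\Z/m_i)^\times$. This product set is large enough to contain one tuple to which generic vanishing applies. Deligne's bound for that tuple holds in every complex embedding, hence also for the original sum.

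\subsection{Polynomial variant}

For fixed $n$ and $d$, Theorem \ref{thm:main} loses a power of $\log q$. This loss can be removed, at the cost of a much worse dependence on the other parameters.

\begin{theorem}\label{thm:poly}
For $r\ge1$, there are explicit exponents $b_{i,t}\ll_{n,d,r}1$ such that the map $P:\F_q^n\to\F_q^r$ with coordinates $P_t(x)=\sum_{i=1}^nx_i^{b_{i,t}}$ satisfies
\[\Delta(P,V(\F_q))\ll_{n,d,r}\frac{q^{(r+k)/2}}{|V(\F_q)|}\]
for every $V$ as in Theorem \ref{thm:main}.
\end{theorem}

\section{Tools}

\subsection{Fourier coefficients and statistical distance}

\begin{lemma}\label{lem:fourier}
Let $S$ be a nonempty finite set, $\vartheta:S\to[0,1)$ a map, and $1\le M\le H$ integers. Suppose that $w(a)=|S|^{-1}\sum_{x\in S}e(a\vartheta(x))$ satisfies $|w(a)|\le\varepsilon$ for $0<|a|\le H$. Then
\[\Delta(\lfloor M\vartheta\rfloor,S)\le \frac MH+O\big(\varepsilon\sqrt M\log 2H\big).\]
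\end{lemma}

\begin{proof}
We may assume $M\ge2$. Selberg's majorant \cite[Chapter 1]{Mon94} is a trigonometric polynomial $g\ge 1_{[0,1/M]}$ of degree at most $H$, with $\hat g(0)=1/M+1/(H+1)$ and
\[|\hat g(a)|\le\frac1{H+1}+\min\Big(\frac1M,\frac1{\pi|a|}\Big)\le2\min\Big(\frac1M,\frac1{|a|}\Big)\qquad(0<|a|\le H).\]
The proportion of $x$ with $\lfloor M\vartheta(x)\rfloor=s$ is therefore at most $1/M+1/H+u_s$, where
\[u_s=\sum_{b\bmod M}v_b\,e(-bs/M),\qquad v_b=\sum_{\substack{0<|a|\le H\\ a\equiv b\bmod M}}\hat g(a)w(a)\ll\frac{\varepsilon\log2H}M.\]
The distance $\Delta$ is the sum of the positive deviations from $1/M$, so it is at most $M/H+\sum_s|u_s|$. By Cauchy--Schwarz and Parseval, $\sum_s|u_s|\le M(\sum_b|v_b|^2)^{1/2}\ll\varepsilon\sqrt M\log2H$.
\end{proof}

\subsection{Degrees and rational points}\label{sec:degrees}

We use three standard facts over $\Fb$ (see \cite[\S2]{Hei83}).
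\begin{itemize}
\item A variety of degree at most $d$ is the zero set of polynomials of degree at most $d$.
\item The closure of its image under a linear map has degree at most $d$.
\item The zero set of a family of polynomials on $\A^N$ is the zero set of $N+1$ general linear combinations of them.
\end{itemize}
A variety over $\F_q$ of dimension at most $k$ and degree at most $d$ has at most $dq^k$ rational points. If it is absolutely irreducible of dimension $k$ and $q>2(k+1)d^2$, then
\begin{equation}\label{eq:LW}
\big||V(\F_q)|-q^k\big|\le d^2q^{k-1/2}+5d^{13/3}q^{k-1}.
\end{equation}
See \cite[Lemma 2.1, Theorem 7.1]{CM06}.

\subsection{Sheaves of rank one}\label{sec:sheaves}

Fix a prime $\ell\ne p$, an isomorphism $\overline\Q_\ell\cong\mathbb{C}$, and a nontrivial character $\psi_0$ of $\F_p$. Sheaves and complexes are constructible and bounded, with $\overline\Q_\ell$ coefficients, and cohomology is taken over $\Fb$.

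For a regular function $f$, we write $\Lc_{\psi_0(f)}$ for the Artin--Schreier sheaf. For a multiplicative character $\omega$ of a finite subfield of $\Fb$, we write $\Lc_{\omega(f)}$ for the Kummer sheaf, extended by zero along $f=0$. Over $\Fb$, we have
\begin{equation}\label{eq:frob}
\Lc_{\psi_0(f)}\cong\Lc_{\psi_0(f^p)},\qquad\Lc_{\omega(f)}\cong\Lc_{\omega'(f^p)}\quad\text{where }\omega'^{\,p}=\omega.
\end{equation}

Let $\chi$ be a Dirichlet character modulo a squarefree $Q\in\F_q[T]$. The Lang torsor of the torus of units of $\F_q[T]/Q$, pulled back by $x\mapsto x-T$, gives a lisse sheaf $\Lc_\chi$ on $\A^1[1/Q]$ over $\F_q$. It has rank one and finite order, depends multiplicatively on $\chi$, and has trace function $x\mapsto\chi(x-T)$. We extend it by zero to $\A^1$. Over $\Fb$,
\begin{equation}\label{eq:split}
\Lc_\chi\cong\bigotimes_{Q(\theta)=0}\Lc_{\omega_\theta(x-\theta)},
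\end{equation}
where $\omega_\theta$ has the same order as the component of $\chi$ at the minimal polynomial of $\theta$. See \cite[Sommes trigonom\'etriques, \S1]{Del77} and \cite{Kat89}. In particular, $\Lc_\chi$ is ramified at some $\theta$ if $\chi\ne1$. Hence distinct characters modulo $Q$ give distinct characters of the absolute Galois group of $\Fb(x)$.

We use Deligne's theorem \cite[3.3.4]{Del80} in the following form. Let $\Fc$ be a sheaf on a variety $X$ over $\F_q$ whose Frobenius eigenvalues at closed points are roots of unity. Then the Frobenius eigenvalues on $H^j_c(X,\Fc)$ are algebraic numbers, \emph{all of whose complex conjugates} have modulus at most $q^{j/2}$.

\subsection{Betti numbers}

Let $\beta(X,\Fc)=\sum_j\dim H^j_c(X,\Fc)$. Suppose that $W\subset\A^N$ is defined by $r\ge1$ equations of degree at most $D$, and that $f,G_1,\dots,G_s$ have degree at most $D$. Katz \cite[Theorem 12]{Kat01} proved that
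\begin{equation}\label{eq:Katz}
\beta\Big(W,\Lc_{\psi_0(f)}\otimes\bigotimes_{j=1}^s\Lc_{\omega_j(G_j)}\Big)\le3\,(s+2+D+sD)^{N+r}.
\end{equation}
We need the exponent to depend only on $k$, which may be much smaller than $N$. To this end we parametrize a variety piecewise by means of its Chow form. This is a version in families of the rational univariate representation, which goes back to Kronecker (see \cite{Rou99}).

\begin{lemma}\label{lem:param}
Let $V\subset\A^N$ be a variety over $\Fb$ of pure dimension $k<N$ and degree at most $d$, and let $D_0=(k+1)d+1$. Then $V$ is a disjoint union of at most $(k+1)d$ reduced locally closed subschemes $V'$, each admitting a universal homeomorphism $\iota:V'\to W$ such that:
\begin{enumerate}
\item $W\subset\A^{2k+2}$ is the zero set of polynomials of degree at most $D_0$;
\item for some $\kappa\ge0$, each of $x_1^{p^\kappa},\dots,x_N^{p^\kappa}$ is the pullback by $\iota$ of a polynomial of degree at most $D_0$.
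\end{enumerate}
\end{lemma}

\begin{proof}
Choose linear forms $y=(y_1,\dots,y_k)$ with no common zero among the points at infinity of $V$. Then $y:V\to\A^k$ is finite.

For each $b\in\A^k$, the vectors $u\in\A^N$ such that $x\mapsto u\cdot x$ is not injective on the fibre $y^{-1}(b)$ form a finite union of hyperplanes. So the constructible set of $(b,u_1,\dots,u_{k+1})$ for which no $u_t$ is injective on $y^{-1}(b)$ has dimension at most $k+(k+1)(N-1)<(k+1)N$. We can therefore fix forms $z_t=u_t\cdot x$ ($1\le t\le k+1$) such that on every fibre of $y$, at least one $z_t$ is injective. The map $\pi=(y,z):V\to\A^{2k+1}$ is finite and injective. By \S\ref{sec:degrees}, $\pi(V)$ is the zero set of polynomials of degree at most $d$.

The Chow form of the projective closure of $V$ is a polynomial in $k+1$ hyperplanes, of degree $\deg V$ in each, which vanishes exactly when they have a common point on that closure \cite[Chapter 3, \S2]{GKZ94}. Let $\Gamma(b;u_0,u)$ be its value at the hyperplanes $y_j(x)=b_j$ ($1\le j\le k$) and $u_0+u\cdot x=0$. This is a polynomial of total degree at most $(k+1)d$. For fixed $b\in\Fb^k$, its zero set shows that
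\begin{equation}\label{eq:chow}
\Gamma(b;u_0,u)=\gamma(b)\prod_{x\in y^{-1}(b)}(u_0+u\cdot x)^{\mu(x)},\qquad\gamma(b)\ne0,\quad1\le\mu(x)\le d.
\end{equation}

Introduce variables $\delta_0$ and $\delta=(\delta_1,\dots,\delta_N)$, and put
\[\Gamma_t=\Gamma(y;\,\delta_0-z_t,\,u_t+\delta).\]
This is a polynomial in $(\delta_0,\delta)$ whose coefficients are polynomials on $\A^{2k+1}$ of degree at most $(k+1)d$. Let $A_{t,j}$ be the coefficient of the monomial $\delta_0^j$. For $x\in V(\Fb)$, let $\mu_t(x)$ be the least $j$ with $A_{t,j}(\pi(x))\neq0$. By \eqref{eq:chow}, $\mu_t(x)$ is the sum of $\mu(x')$ over the $x'\in V$ with $y(x')=y(x)$ and $z_t(x')=z_t(x)$. Hence $\min_t\mu_t(x)=\mu(x)$, and the minimum is attained at $t$ exactly when $x$ is the only such $x'$.

For $1\le t\le k+1$ and $1\le\mu\le d$, let $V'$ be the set of $x$ for which the minimum equals $\mu$ and is first attained at $t$. These sets partition $V$. Inside $V$, the set $V'$ is defined by $A_{t,\mu}\neq0$ and the equations
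\begin{equation}\label{eq:piece}
A_{s,j}=0\quad(j<\mu,\ 1\le s\le k+1),\qquad A_{s,\mu}=0\quad(s<t).
\end{equation}
Let $W$ be the set of $(v,w)\in\pi(V)\times\A^1$ satisfying \eqref{eq:piece} and $wA_{t,\mu}(v)=1$. The map $\iota=(\pi,1/(A_{t,\mu}\circ\pi)):V'\to W$ is finite and bijective on $\Fb$-points, so it is a universal homeomorphism, and (1) holds.

Let $x\in V'(\Fb)$. In \eqref{eq:chow}, only the factor belonging to $x$ vanishes at $(u_0,u)=(-z_t(x),u_t)$. So the homogeneous part of degree $\mu$ of $\Gamma_t$ at $\pi(x)$ is
\[A_{t,\mu}(\pi(x))\,(\delta_0+\delta\cdot x)^\mu.\]
Write $\mu=p^\kappa\mu'$ with $p\nmid\mu'$, and let $A'_i$ be the coefficient of $\delta_0^{\mu-p^\kappa}\delta_i^{p^\kappa}$ in $\Gamma_t$. Comparing coefficients gives $A_i'(\pi(x))=\mu'A_{t,\mu}(\pi(x))\,x_i^{p^\kappa}$. Thus $x_i^{p^\kappa}$ is the pullback of $wA_i'/\mu'$, which proves (2).
\end{proof}

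\begin{proposition}\label{prop:betti}
Let $X\subset\A^N$ have type $(k,d)$ over $\Fb$. Let $R\ge1$ and $0\le s\le R$, and let $f,G_1,\dots,G_s$ be polynomials over $\Fb$ of degree at most $d$. Then, for all characters $\omega_1,\dots,\omega_s$,
\[\beta\Big(X,\Lc_{\psi_0(f)}\otimes\bigotimes_{j=1}^s\Lc_{\omega_j(G_j)}\Big)\le\frac{B(k,d,R)}{k+1}.\]
\end{proposition}

\begin{proof}
Adding coordinates, we may assume that $N>k$. Let $V\supset X$ be as in the definition of the type. Replace each component of $V$ of dimension less than $k$ by a $k$-dimensional cylinder over it. This does not increase the degree. The old $V$ is the zero set of polynomials of degree at most $d$, so $X$ is still cut out in the new $V$ by such polynomials.

Let $\iota:V'\to W$ be one of the pieces given by Lemma \ref{lem:param}, and put $D=3kd^2\ge dD_0$. If $g$ has degree at most $d$, then $g^{p^\kappa}$ is a polynomial of degree at most $d$ in the $x_i^{p^\kappa}$. It is therefore the pullback of a polynomial $\tilde g$ of degree at most $D$.

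It follows that $X\cap V'=\iota^{-1}(W')$, where $W'\subset W$ is the zero set in $\A^{2k+2}$ of polynomials of degree at most $D$. By \S\ref{sec:degrees}, $2k+3$ such polynomials suffice. By \eqref{eq:frob}, our sheaf on $X\cap V'$ is the pullback of $\Lc_{\psi_0(\tilde f)}\otimes\bigotimes_j\Lc_{\omega_j'(\tilde G_j)}$ for suitable $\omega_j'$. Universal homeomorphisms do not change \'etale cohomology, so \eqref{eq:Katz} bounds the sum of the Betti numbers on $X\cap V'$ by
\[3(R+2+D+RD)^{4k+5}\le3(3RD)^{4k+5}=3(9kd^2R)^{4k+5}.\]
In the lexicographic order of $(\mu,t)$, each piece is open in the union of itself and the later ones. By excision, $\beta$ is at most the sum of the bounds over the pieces. We conclude since $3(k+1)^2d\le(9kd^2R)^2$ and $4k+7\le11k$.
\end{proof}

\subsection{Generic vanishing, one variable at a time}

In this subsection, everything is over $\Fb$. A set of negative dimension is empty, and the dimension of a point of a scheme is that of its closure.

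\begin{definition}
A complex $K$ on $\A^s$ has \emph{level $\le c$} if $\dim\supp\Hc^j(K)\le c-j$ for all $j$, that is, if $K[c]$ is semiperverse. We then let
\[\rk_c(K)=\sum_{v=0}^s\rk_{c,v}(K),\qquad\rk_{c,v}(K)=\sum_{\dim\xi=v}\dim\Hc^{c-v}(K)_{\bar\xi},\]
where $\xi$ runs over the points of the scheme $\A^s$. Only finitely many terms are nonzero.
\end{definition}

On $\A^0$, having level $\le c$ means having no cohomology in degrees above $c$. The mechanism of the next lemma is that of Katz and Laumon \cite{KL85}. Bah and Shuddhodan \cite{BS26} also bound the number of exceptional characters one coordinate at a time, on tori, with constants depending on the ambient dimension. We only need vanishing in high degrees, which allows a direct count.

\begin{lemma}\label{lem:step}
Let $K$ have level $\le c$ on $\A^1\times\A^{s-1}$, and let $\pi$ be the projection to $\A^{s-1}$. Sheaves on $\A^1$ are pulled back by the first coordinate.
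\begin{enumerate}
\item If $\Lc$ is a sheaf on $\A^1$ and $\dim\supp R^2\pi_!(\Hc^j(K)\otimes\Lc)\le c-j-2$ for all $j$, then $R\pi_!(K\otimes\Lc)$ has level $\le c$.
\item Let $(\Lc_a)$ be a family of sheaves on $\A^1$ of generic rank one, giving pairwise distinct characters of the absolute Galois group of $\Fb(x)$. Then $R\pi_!(K\otimes\Lc_a)$ has level $\le c$ for all but at most $\rk_c(K)$ indices $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $j$, and put $\Fc=\Hc^j(K)$ and $v=c-j$. Let $Z$ be the closure of $\supp\Fc$, so that $\dim Z\le v$. The set
\[Y=\{y\in\A^{s-1}:\A^1\times\{y\}\subset Z\}\]
is closed, of dimension at most $v-1$. The sheaf $R^0\pi_!(\Fc\otimes\Lc)$ is supported on $\pi(Z)$. The fibres of $Z$ are finite outside $Y$, so $R^1\pi_!$ and $R^2\pi_!$ are supported on $Y$. The higher direct images vanish. Under the hypothesis of (1), we thus have $\dim\supp R^i\pi_!(\Fc\otimes\Lc)\le c-j-i$ for all $i$. The spectral sequence
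\[R^i\pi_!(\Hc^j(K)\otimes\Lc)\Rightarrow\Hc^{i+j}(R\pi_!(K\otimes\Lc))\]
gives (1).

For (2), the hypothesis of (1) holds for $\Lc_a$ unless, for some $j$, the sheaf $R^2\pi_!(\Fc\otimes\Lc_a)$ is nonzero at the generic point $y$ of a component of $Y$ of dimension $v-1$. Let $\Omega$ be an algebraic closure of the residue field of $y$. Let $\xi$ be the generic point of $\A^1\times\overline{\{y\}}$, which has dimension $v$. The stalk in question is $H^2_c(\A^1_\Omega,\Fc\otimes\Lc_a)$. Up to a Tate twist, this is the space of coinvariants of $(\Fc\otimes\Lc_a)_{\bar\xi}$ under the absolute Galois group of $\Omega(x)$. It is nonzero only if the inverse of the character of $\Lc_a$ is a quotient of $\Fc_{\bar\xi}$.

Since $\Fb$ is algebraically closed, this Galois group surjects onto that of $\Fb(x)$, so the characters remain distinct. Hence at most $\dim\Fc_{\bar\xi}$ indices are excluded by the pair $(j,y)$. Summing over these pairs gives at most $\rk_c(K)$.
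\end{proof}

\begin{corollary}[cf. \cite{KL85,FK01}]\label{cor:KL}
If $K$ has level $\le c$ on $\A^s$, there is a linear form $h$ such that $H^i_c(\A^s,K\otimes\Lc_{\psi_0(h)})=0$ for all $i>c$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:step}(2) $s$ times, with the infinite family $(\Lc_{\psi_0(ax)})_{a\in\Fb}$.
\end{proof}

This qualitative statement lets us bound the number of exceptions in Lemma \ref{lem:step} by Betti numbers.

\begin{lemma}\label{lem:rank}
Let $K$ have level $\le c$ on $\A^s$, and let $0\le v\le s$. There are an affine subspace $\Lambda\subset\A^s$ and a polynomial $h$ of degree at most $1$ such that
\[\rk_{c,v}(K)\le\dim H^{c-v}_c(\Lambda,K\otimes\Lc_{\psi_0(h)}).\]
\end{lemma}

\begin{proof}
Put $j=c-v$. For each $\xi$ contributing to $\rk_{c,v}(K)$, choose a dense open subset $O_\xi$ of its closure on which $\Hc^j(K)$ has constant rank, the $O_\xi$ being disjoint. A general affine subspace $\Lambda$ of codimension $v$ meets each $O_\xi$, and satisfies $\dim(\Lambda\cap\supp\Hc^i(K))\le j-i$ for all $i$.

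So $K'=K|_\Lambda$ has level $\le j$. In particular, $\Hc^i(K')=0$ for $i>j$. The sheaf $\Hc^j(K')$ has finite support, and the dimensions of its stalks add up to at least $\rk_{c,v}(K)$.

The truncation $\tau_{<j}K'$ also has level $\le j$. Choose $h$ for it by Corollary \ref{cor:KL}, and put $\Lc=\Lc_{\psi_0(h)}$. The claim follows from the exact sequence
\[H^j_c(\Lambda,K'\otimes\Lc)\to H^0_c(\Lambda,\Hc^j(K')\otimes\Lc)\to H^{j+1}_c(\Lambda,\tau_{<j}K'\otimes\Lc)=0.\qedhere\]
\end{proof}

\section{Proofs of Theorem \ref{thm:sums} and Corollary \ref{cor:universal}}

\subsection{The family of conjugate sums}

Put $c=c(X,F)$ and $B=B(k,d,R)$. After multiplying $f$ by an element of $\F_q$, we may assume that $\psi=\psi_0\circ\operatorname{Tr}_{\F_q/\F_p}$. For $a=(a_1,\dots,a_n)\in\prod_i(\Z/m_i)^\times$, let
\[S(a)=\sum_{x\in X(\F_q)}\psi(f(x))\prod_{i=1}^n\chi_i^{a_i}(F_i(x)-T).\]
We want to bound $S(1,\dots,1)$. As $Q_i$ is squarefree, $m_i$ is prime to $p$. So $p,m_1,\dots,m_n$ are pairwise coprime. The cyclotomic field generated by the roots of unity of these orders thus has an automorphism $\sigma_a$ which fixes the $p$th roots of unity and raises the $m_i$th roots of unity to the power $a_i$, for each $i$. Then
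\begin{equation}\label{eq:conj}
S(a)=\sigma_a\big(S(1,\dots,1)\big).
\end{equation}

\subsection{Finding one good conjugate}

\begin{proposition}\label{prop:good}
There is $a\in\prod_i(\Z/m_i)^\times$ such that the sheaf
\[\Fc_a=\Lc_{\psi_0(f)}\otimes\bigotimes_{i=1}^nF_i^*\Lc_{\chi_i^{a_i}}\]
satisfies $H^j_c(X,\Fc_a)=0$ for all $j>c$.
\end{proposition}

\begin{proof}
For $0\le i\le n$, let $F_{>i}=(F_{i+1},\dots,F_n):X\to\A^{n-i}$. We choose $a_1,a_2,\dots$ in turn so that
\[K_i=R(F_{>i})_!\Big(\Lc_{\psi_0(f)}\otimes\bigotimes_{t\le i}F_t^*\Lc_{\chi_t^{a_t}}\Big)\]
has level $\le c$. The case $i=n$ is the proposition.

For $i=0$, let $Y_v\subset\A^n$ be the constructible set over which the fibres of $F|_X$ have dimension $v\ge0$. By the definition of $c$, we have $\dim Y_v+2v\le c$. The sheaf $\Hc^j(K_0)$ is supported on the union of the $Y_v$ with $2v\ge j$, which has dimension at most $c-j$. So $K_0$ has level $\le c$.

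Suppose that $i<n$ and that $K_i$ has level $\le c$. Let $\Lambda\subset\A^{n-i}$ be an affine subspace and $h$ a polynomial of degree at most $1$. By proper base change and the projection formula,
\[H^j_c(\Lambda,K_i\otimes\Lc_{\psi_0(h)})=H^j_c\Big(F_{>i}^{-1}(\Lambda),\ \Lc_{\psi_0(f+h\circ F_{>i})}\otimes\bigotimes_{t\le i}F_t^*\Lc_{\chi_t^{a_t}}\Big).\]
The subvariety $F_{>i}^{-1}(\Lambda)$ of $X$ has type $(k,d)$, and $f+h\circ F_{>i}$ has degree at most $d$. By \eqref{eq:split}, the last factor is a product of at most $R$ Kummer sheaves in the polynomials $F_t-\theta$. Lemma \ref{lem:rank} and Proposition \ref{prop:betti} give $\rk_{c,v}(K_i)\le B/(k+1)$ for every $v$. Moreover $\rk_{c,v}(K_i)=0$ for $v>k$, since $K_i$ is supported on the image of $X$. Hence
\[\rk_c(K_i)\le B<\varphi(m_{i+1}).\]

By \S\ref{sec:sheaves}, the $\varphi(m_{i+1})$ sheaves $\Lc_{\chi_{i+1}^b}$, with $b\in(\Z/m_{i+1})^\times$, give distinct Galois characters. By Lemma \ref{lem:step}(2), the complex $R\pi_!(K_i\otimes\Lc_{\chi_{i+1}^b})$ has level $\le c$ for some $b$. With $a_{i+1}=b$, this complex is $K_{i+1}$, again by the projection formula.
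\end{proof}

\subsection{Proof of Theorem \ref{thm:sums}}

Take $a$ as in Proposition \ref{prop:good}. The sheaf $\Fc_a$ is defined over $\F_q$, and the Grothendieck--Lefschetz formula gives
\[S(a)=\sum_{j\le c}(-1)^j\operatorname{tr}\big(\mathrm{Frob}_q\mid H^j_c(X,\Fc_a)\big).\]
By Proposition \ref{prop:betti}, this is a signed sum of at most $B$ eigenvalues. By Deligne's theorem, every complex conjugate of each eigenvalue has modulus at most $q^{c/2}$. So every conjugate of $S(a)$ has modulus at most $Bq^{c/2}$. By \eqref{eq:conj}, $S(1,\dots,1)$ is one of them.\qed

\subsection{Proof of Corollary \ref{cor:universal}}

Let $J=\lceil C_1k\log(2nd)\rceil$, with $C_1\ge1$ to be chosen. Split the first $nJ$ odd primes other than $p$ into $n$ sets of size $J$. For each such prime $\lambda$, choose an irreducible polynomial in $\F_q[T]$ of degree $\lambda-1$ and a character of order $\lambda$ modulo it. The character exists since $\lambda\mid q^{\lambda-1}-1$. Let $Q_i$ and $\chi_i$ be the products of these polynomials and characters over the $i$th set.

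The orders $m_i$ are pairwise coprime, $\varphi(m_i)\ge2^J$, and $R\le(nJ+2)^3$. Thus $\log B(k,d,R)\ll k\log(2ndC_1)$. For a large enough absolute constant $C_1$, we get $B(k,d,R)<2^J\le(2nd)^{C'k}$. The function $t(x)=\prod_i\chi_i(x_i-T)$ has modulus $1$, because no $Q_i$ has a root in $\F_q$. It remains to apply Theorem \ref{thm:sums} with $X=V$ and $F$ the identity.\qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:images}, and of Corollary \ref{cor:main}}

\subsection{Construction of $\rho$}

Split the first $4nL$ primes not dividing $q(q-1)$ into consecutive blocks $\mathcal P_1,\dots,\mathcal P_n$ of size $4L$. These primes are odd. At most $L+1$ primes divide $q(q-1)$, and $n\le L$, so by Chebyshev's estimate the chosen primes are $O(L^2\log2L)$.

Let $\lambda$ be one of them, and let $o\ge2$ be the order of $q$ modulo $\lambda$. The polynomial $\Phi_\lambda=1+T+\dots+T^{\lambda-1}$ is a product of distinct irreducible polynomials $\varpi\in\F_q[T]$ of degree $o$. Modulo each $\varpi$, the element $T$ is a primitive $\lambda$th root of unity. For $u$ prime to $\Phi_\lambda$, define $\ind_\varpi(u)$ and $\ind_\lambda(u)$ in $\Z/\lambda$ by
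\[u^{(q^o-1)/\lambda}\equiv T^{\ind_\varpi(u)}\pmod\varpi,\qquad\ind_\lambda(u)=\sum_{\varpi\mid\Phi_\lambda}\ind_\varpi(u).\]
Then $\ind_\lambda:(\F_q[T]/\Phi_\lambda)^\times\to\Z/\lambda$ is a surjective homomorphism. It is defined at $x-T$ for every $x\in\F_q$, since $o\ge2$. We let $\rho(x)\in[0,1)$ be given by
\begin{equation}\label{eq:rho}
\rho(x_1,\dots,x_n)\equiv\sum_{i=1}^n\sum_{\lambda\in\mathcal P_i}\frac{\ind_\lambda(x_i-T)}{\lambda}\pmod1.
\end{equation}

One need not factor $\Phi_\lambda$ to evaluate this. Compute $w=u^{(q^o-1)/\lambda}\bmod\Phi_\lambda$ by repeated squaring. Then
\[\ind_\lambda(u)\equiv\sum_{j=0}^{\lambda-1}j\cdot\frac{\deg\gcd(\Phi_\lambda,w-T^j)}{o}\pmod\lambda.\]
So $\rho(x)$ is computed exactly and deterministically with $(2L)^{O(1)}$ bit operations and operations in $\F_q$.

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:images}}

Theorem \ref{thm:main} is the case of Theorem \ref{thm:images} where $X=V$ and $F$ is the identity, as then $c(X,F)=\dim V\le k$. We prove the latter.

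Let $Q_i=\prod_{\lambda\in\mathcal P_i}\Phi_\lambda$, which is squarefree. The formula
\[\chi_i(u)=e\Big(\sum_{\lambda\in\mathcal P_i}\ind_\lambda(u)/\lambda\Big)\]
defines a character modulo $Q_i$ of order $\prod_{\lambda\in\mathcal P_i}\lambda$, and
\begin{equation}\label{eq:weyl}
e(a\rho(x))=\prod_{i=1}^n\chi_i^a(x_i-T)\qquad(a\in\Z,\ x\in\F_q^n).
\end{equation}
Here $R=\sum_i\deg Q_i\ll L^5$, so that $B=B(k,d,R)\le(2dL)^{O(k)}$. Put
\[\varepsilon=\frac{Bq^{c(X,F)/2}}{|X(\F_q)|},\qquad H=q^{2n}\le2^{2L}.\]
It suffices to show that
\begin{equation}\label{eq:goal}
\Delta(E_M\circ F,X(\F_q))\ll L\,\varepsilon\sqrt M.
\end{equation}

Since $|X(\F_q)|\le dq^n$ and $B\ge d^2$, we have $\varepsilon\ge\sqrt{B/H}$. If $B\ge H$ or $M\ge H$, then $\varepsilon\sqrt M\ge1$ and \eqref{eq:goal} is trivial. So assume that $B<H$ and $M<H$.

An integer $a$ with $0<|a|\le H$ has at most $2L$ prime factors. The order $m_i$ of $\chi_i^a$ is therefore a product of at least $2L$ primes from $\mathcal P_i$. These orders are pairwise coprime, and $\varphi(m_i)\ge2^{2L}\ge H>B$. By \eqref{eq:weyl} and Theorem \ref{thm:sums},
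\[\frac1{|X(\F_q)|}\Big|\sum_{x\in X(\F_q)}e\big(a\rho(F(x))\big)\Big|\le\varepsilon\qquad(0<|a|\le H).\]
Now \eqref{eq:goal} follows from Lemma \ref{lem:fourier}, since $\log2H\ll L$ and $M/H\le\sqrt{M/H}\le\varepsilon\sqrt M$.\qed

\subsection{Proof of Corollary \ref{cor:main}}

If $C_\eta$ is large, \eqref{eq:LW} applied to the absolutely irreducible component gives $|V(\F_q)|\ge q^k/2$. As $L\le2n\log_2q$, the condition $q\ge(2nd)^{C_\eta}$ also gives $2(2dL)^C\le q^{\eta/2}$ for large $C_\eta$. The bound of Theorem \ref{thm:main} is then at most $q^{\eta k/2}\sqrt{M/q^k}$.\qed

\medskip

Example \ref{ex:sources} follows from Theorem \ref{thm:images} in the same way. For its first part, put $q_0=q^{s/n}$. Then $L\le2n^2\log_2q_0$, so that $2(2dL)^{C}\le q_0^{\eta/2}$ when $q_0\ge(2nd)^{C_\eta}$ with $C_\eta$ large.

\section{Proof of Theorem \ref{thm:poly}}

Here we replace the choice of a conjugate by a twist that is too wildly ramified to be exceptional.

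Put $d_0=d$. Given $d_{i-1}$, let $b_{i,1}<\dots<b_{i,r}$ be the $r$ smallest integers prime to $p$ that exceed $B(k,d_{i-1},1)+1$, and put $d_i=b_{i,r}$. Then $d_{i-1}<d_i\le B(k,d_{i-1},1)+2r+1$, so the exponents are bounded in terms of $n,d,r$.

A nontrivial linear combination of $P_1,\dots,P_r$ has the form $f=\sum_if_i(x_i)$, where the degree of $f_i$ is one of the $b_{i,t}$. Let $K_0$ be the constant sheaf on $V$, extended by zero to $\A^n$; it has level $\le k$. Define $K_i=R\pi_!(K_{i-1}\otimes\Lc_{\psi_0(f_i)})$ on $\A^{n-i}$, where $\pi$ forgets $x_i$. We claim that
\begin{equation}\label{eq:R2}
R^2\pi_!(\Hc^j(K_{i-1})\otimes\Lc_{\psi_0(f_i)})=0\qquad\text{for all }i,j.
\end{equation}

Suppose that the stalk at some $y\in\Fb^{n-i}$ is nonzero. Let $G$ be the restriction of $K_{i-1}$ to the line $\A^1\times\{y\}$, and let $\Fc=\Hc^j(G)$. As in Lemma \ref{lem:step}, $\Lc_{\psi_0(-f_i)}$ is a quotient of $\Fc$ on a dense open subset. A lisse sheaf on $\A^1$ is the direct image of its restriction to such a subset. By adjunction, we get a morphism $\Fc\to\Lc_{\psi_0(-f_i)}$ on $\A^1$ whose cokernel has finite support. Let $\mathcal N$ be its kernel.

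For all but finitely many $a\in\Fb$, the twists by $\Lc=\Lc_{\psi_0(ax)}$ of $\mathcal N$ and of all cohomology sheaves of $G$ have $H^2_c=0$. Fix such an $a$. Then the map
\[H^1_c(\A^1,\Fc\otimes\Lc)\to H^1_c(\A^1,\Lc_{\psi_0(ax-f_i)})\]
is surjective. Its target has dimension $\deg f_i-1$, since $\deg f_i\ge2$ is prime to $p$. The spectral sequence for $H^*_c(\A^1,G\otimes\Lc)$ has only the columns $0$ and $1$, so it degenerates, and
\[\deg f_i-1\le\dim H^{j+1}_c(\A^1,G\otimes\Lc).\]
The last group is a cohomology group of $V\cap\{(x_{i+1},\dots,x_n)=y\}$ with coefficients in the Artin--Schreier sheaf of $ax_i+\sum_{t<i}f_t(x_t)$. This polynomial has degree at most $d_{i-1}$. Proposition \ref{prop:betti} gives $\deg f_i-1\le B(k,d_{i-1},1)$, contrary to the choice of the exponents. This proves \eqref{eq:R2}.

By Lemma \ref{lem:step}(1), every $K_i$ has level $\le k$. For $i=n$, this says that $H^j_c(V,\Lc_{\psi_0(f)})=0$ for $j>k$. The trace formula, Deligne's theorem and Proposition \ref{prop:betti} give
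\[\Big|\sum_{x\in V(\F_q)}\Psi(P(x))\Big|\le B(k,d_n,1)\,q^{k/2}\]
for every nontrivial character $\Psi$ of $\F_q^r$. By Cauchy--Schwarz and Parseval,
\[\Delta(P,V(\F_q))\le B(k,d_n,1)\,\frac{q^{(r+k)/2}}{|V(\F_q)|},\]
which is the required bound.\qed

\end{document}
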